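# Partner orbits on negatively curved surfaces give the random matrix form factor to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sieber and Richter argued that self-crossing closed geodesics and their partners produce the term $-2\tau^2$ of the GOE spectral form factor. Müller, Heusler, Braun, Haake and Altland extended the argument to all orders. We prove that the Sieber–Richter sum over all self-crossings converges to $-2\tau^2$ on every closed oriented surface of variable negative curvature. We also prove that partner orbits with well-separated encounters give every Taylor coefficient of the random matrix form factor, in each of Dyson's three classes.

## 1. Introduction

Let $M=\Gamma\backslash X$ be a smooth, closed, connected, oriented surface of negative curvature. For an oriented closed geodesic $\gamma$, with length $\ell_\gamma$ and linearized Poincaré map $\mathcal P_\gamma$, put
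$$J_\gamma=|\det(I-\mathcal P_\gamma)|,\qquad A_\gamma=\ell_\gamma J_\gamma^{-1/2}.$$
The Heisenberg time at wave number $k$ is $T=k\operatorname{Area}(M)$. Fix $f\in C_c^\infty((0,\infty))$ and put
$$\langle\gamma,\gamma'\rangle=\frac{A_\gamma\overline{A_{\gamma'}}}{T^2}\,e^{ik(\ell_\gamma-\ell_{\gamma'})}\,f\Big(\frac{\ell_\gamma+\ell_{\gamma'}}{2T}\Big).\tag{1.1}$$
Up to the exponentially small contribution of iterated geodesics, Gutzwiller's trace formula formally identifies $\sum\langle\gamma,\gamma'\rangle$ with $\int K(\tau)f(\tau)\,d\tau$. Here $K$ is the form factor of the Laplace spectrum. For generic $M$, the Bohigas–Giannoni–Schmit conjecture [BGS] predicts
$$K(\tau)=2\tau-\tau\log(1+2\tau)=2\tau-2\tau^2+2\tau^3-\cdots\qquad(\tau\text{ small}).$$

### Previous results

Berry [B] obtained $2\tau$ from the pairs with $\gamma'=\gamma$ or $\gamma'=\bar\gamma$, the reverse of $\gamma$. Sieber and Richter [SR] obtained $-2\tau^2$ from self-crossing geodesics and their partners; see also [S, TR]. Müller et al. [MHBHA] obtained the whole series from more general partners, and [JMS] treats discrete symmetries. A recent survey is [MS]. These off-diagonal calculations are heuristic. They linearize the flow, equate the amplitudes of partners, and replace orbit counts by ergodic averages without error estimates.

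On the rigorous side, the sum rule behind the diagonal term is treated in [PS2]. Huynh and Kunze [HK] and Huynh [H] constructed partners and estimated their length differences in constant curvature. Egidi and Knieper [EK] did so for Sieber–Richter pairs in variable curvature. Self-crossings are counted in [PS1, L], and clusters of partners in a symbolic model in [GO]. Rigorous random matrix statistics for random surfaces and random perturbations [Ru, N, M] concern the diagonal term. We know of no earlier proof of convergence for any off-diagonal term, even in constant curvature.

### New results

A *self-crossing* is an ordered pair $(c_1,c_2)$ of geodesic loops with the same base point and distinct initial vectors, such that $c_1c_2$ is a closed geodesic $\gamma$. Its *partner* $\gamma'$ is the closed geodesic freely homotopic to $c_1c_2^{-1}$.

**Theorem 1.** *Let $0<\delta<1$, and let $\varphi\in C_c^\infty(\mathbb R)$ be even with $\varphi(0)=1$. Then*
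$$\lim_{k\to\infty}\ \sum_{\text{self-crossings}}\big(\langle\gamma,\gamma'\rangle+\langle\gamma',\gamma\rangle\big)\,\varphi\big(k^\delta(\ell_\gamma-\ell_{\gamma'})\big)=-2\int\tau^2f(\tau)\,d\tau .$$

The factor $\varphi$ is the usual energy average, here over a window of width $k^\delta$. There is no restriction on the lengths of the loops.

For the second theorem, let $\Pi$ be an irreducible unitary representation of $\Gamma$ with finite image. Let $N$ be its dimension and $\iota\in\{1,0,-1\}$ its Frobenius–Schur indicator. In (1.1), replace $A_\gamma$ by $A_\gamma\operatorname{tr}\Pi(\gamma)$ and take $T=Nk\operatorname{Area}(M)$. This corresponds to the Laplacian twisted by $\Pi$; the ordinary Laplacian has $N=\iota=1$.

Put $\mathcal K_0(k)=\sum_\gamma(\langle\gamma,\gamma\rangle+\langle\gamma,\bar\gamma\rangle)$. For $m\ge1$, let $\mathcal K_m(k)$ be the sum of (1.1) over the partners of order $m$ in the sense of [MHBHA], with encounters separated by links of length at least $R$. The exact definition is (2.5). Here $R=R(k)$ is any continuous function with $R/\log k\to\infty$ and $R/k\to0$.

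**Theorem 2.** *Define $c_m$ by*
$$\sum_{m\ge0}c_m\tau^{m+1}=(1+\iota^2)\tau-\tau\log(1+2\iota\tau).$$
*For every $m\ge0$ and $0<\delta<1$,*
$$\lim_{K\to\infty}K^{-\delta}\int_K^{K+K^\delta}\Big|\mathcal K_m(k)-c_m\int\tau^{m+1}f(\tau)\,d\tau\Big|\,dk=0 .$$

For $\iota=1,0,-1$ the series is the small-time form factor of the GOE, the GUE, and the GSE with doubled levels, respectively. The limit depends neither on the metric nor on the cutoffs used to define an encounter.

These are theorems about periodic orbit sums, and they do not prove the Bohigas–Giannoni–Schmit conjecture. Pairs that are not partners are not estimated. Indeed, the theorems also hold for arithmetic surfaces, where GOE statistics are expected to fail. For $m\ge2$ we do not treat links shorter than $R$.

### Method

The absolute values of the terms of $\mathcal K_m$ add up to order $k^{2m}$, while the limit is of order one. The limit is a subleading term, so a relative error $1/k$ in the leading term would change it. We therefore do not linearize. We express length differences and amplitude ratios through the Liouville density on $\partial X\times\partial X$.

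This density is only Hölder continuous, which is not enough. The key point, Proposition 3, is that the particular combination arising from $A_\gamma A_{\gamma'}$ has one more derivative.

Throughout, $\alpha$ is an arbitrary number in $(0,1)$, on which constants may depend. The letter $\kappa$ denotes small positive constants, and $\|\cdot\|$ is the $C^{1/2}$ norm. Besides standard hyperbolic dynamics, we use two theorems about the geodesic flow $\phi^t$ of a closed negatively curved surface.

* **Hurder–Katok [HuK].** The weak stable and unstable bundles are $C^{1+\alpha}$ for every $\alpha<1$.
* **Dolgopyat [D].** The flow mixes exponentially for Liouville measure: the covariance of $f_1$ and $f_2\circ\phi^t$ is $O(e^{-\kappa t}\|f_1\|\|f_2\|)$.

Approximation by sums of products extends the second statement, with smaller $\kappa$, to integrals of $F(v,\phi^tv)$ with $F$ Hölder.

## 2. Encounters and partners

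### The boundary

Fix $o\in X$ and parametrize $\partial X$ counterclockwise by the visual angle at $o$. We use the following notation.

* $\pi v$ is the base point of $v\in SX$, and $v^\pm$ are its endpoints.
* $B_\xi$ is the Busemann function with $B_\xi(o)=0$. The field $\mathbf n_\xi=\nabla B_\xi$ points away from $\xi$.
* $P_\xi(x)$ is the derivative at $\xi$ of the visual angle at $x$.
* $U(v)>0$ is the curvature of the unstable horocycle, and $\lambda(v,t)=\exp\int_0^tU(\phi^rv)\,dr$.

By Hurder–Katok, $v^\pm$ and $\mathbf n_\xi(x)$ are locally $C^{1+\alpha}$, and $P$ is locally $C^\alpha$. Liouville measure has mass $\Omega=2\pi\operatorname{Area}(M)$ on $SM$. With $x=\pi v$, $\xi=v^-$, $\eta=v^+$ and arclength $r$, it is
$$dv=P_\xi(x)\,dx\,d\xi=\rho(\xi,\eta)\,d\xi\,d\eta\,dr ,\tag{2.1}$$
where $\rho$ is positive, symmetric and locally $C^\alpha$ off the diagonal.

The function $\dot B_\xi=\partial_\xi B_\xi$ has gradient $P_\xi\mathbf n_\xi^\perp$. So it is constant along geodesics issuing from $\xi$, and
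$$P_\xi(\pi\phi^tv)=P_\xi(\pi v)/\lambda(v,t)\qquad(v^-=\xi).\tag{2.2}$$
Put $G(\xi,\eta)=B_\xi(x)+B_\eta(x)$, for any $x$ on the geodesic $(\xi,\eta)$. Such an $x$ is a critical point of $B_\xi+B_\eta$, so $\partial_\xi G=\dot B_\xi(x)$. Since $P_\xi\,dx=d\dot B_\xi\,dr$, (2.1) gives the classical identity
$$\partial_\eta\partial_\xi G=\rho.\tag{2.3}$$
For $g\in\Gamma$, with derivative $g'$ on $\partial X$, we have
$$\begin{aligned}\rho(g\xi,g\eta)\,g'(\xi)g'(\eta)&=\rho(\xi,\eta),\\ G(g\xi,g\eta)&=G(\xi,\eta)-B_\xi(g^{-1}o)-B_\eta(g^{-1}o).\end{aligned}\tag{2.4}$$

The functions $B_\xi$ and $\log P_\xi$ are smooth in $x$, and their derivatives of each positive order are uniformly bounded. For $B_\xi$ this is the stable manifold theorem. For $v,w$ on one unstable horocycle, (2.2) gives
$$\log\frac{P_\xi(\pi w)}{P_\xi(\pi v)}=\int_0^\infty\big(U(\phi^{-t}v)-U(\phi^{-t}w)\big)\,dt.$$
This can be differentiated any number of times along the horocycle, which $\phi^{-t}$ contracts exponentially. Together with (2.2), it proves the claim for $P_\xi$.

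### Coordinates

For $v\in SX$ put
$$s=\frac{P_{v^-}(\pi v)}{\rho(v^-,v^+)}\int_{v^-}^{\xi}\rho(\cdot,v^+),\qquad u=\frac1{P_{v^-}(\pi v)}\int_{v^+}^{\eta}\rho(v^-,\cdot).$$
These coordinates do not depend on $o$. In them $\rho\,d\xi\,d\eta=\rho_v\,ds\,du$, where
$$\rho_v(s,u)=\frac{\rho(\xi,\eta)\rho(v^-,v^+)}{\rho(\xi,v^+)\rho(v^-,\eta)} .$$
In particular $\rho_v=1$ on both axes. Put $G_v(s,u)=\int_0^s\int_0^u\rho_v$. By (2.3), $G-G_v$ is a function of $s$ plus a function of $u$. The same holds for $\log\rho-\log\rho_v$.

Let $\sigma_v(s,u)$ be the vector with endpoints $\xi(s),\eta(u)$ whose strong stable leaf meets the strong unstable leaf of $v$. By (2.2),
$$\phi^t\sigma_v(s,u)=\sigma_{\phi^tv}(s/\lambda,\lambda u),\qquad\lambda=\lambda(v,t).$$

### Encounters

Fix a small $c>0$. For $l\ge2$, an *$l$-encounter* is a triple $e=(v,s,u)$ with
$$v\in SM,\quad s=(s_2,\dots,s_l),\quad u=(u_2,\dots,u_l),\quad |s|=c,\quad 0<|u|<c .$$
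Set $s_1=u_1=0$ and read indices modulo $l$. The *duration* $t(e)$ is defined by $\lambda(v,t(e))|u|=c$. The $i$-th *stretch* is $\phi^t\sigma_v(s_i,u_i)$, $0\le t\le t(e)$. It runs from its *entrance* to its *exit*. Define
$$\Delta(e)=\sum_{i=1}^l\big(G_v(s_i,u_i)-G_v(s_i,u_{i+1})\big),\qquad a(e)=\prod_{i=1}^l\sqrt{\rho_v(s_i,u_i)\rho_v(s_i,u_{i+1})}.$$
The flow $(v,s,u)\mapsto(\phi^tv,s/\lambda,\lambda u)$ preserves these expressions and the measure $dv\,ds\,du$. Let $\nu$ be the induced finite measure on encounters, so that $dv\,ds\,du=d\nu\,dt$.

### Diagrams

Divide an oriented circle into consecutive arcs called stretch 1, link 1, …, stretch $L$, link $L$. A *diagram* $D$ gives each stretch a sign, and partitions the stretches into $V$ ordered lists of lengths $l_1,\dots,l_V\ge2$. The lists themselves are not numbered. The initial point of a stretch is called its entrance if the sign is $+$, and its exit if the sign is $-$.

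Now delete the stretches, and within each list join the $i$-th entrance to the $(i+1)$-st exit, cyclically. We require the result to be a single circle. The *order* of $D$ is $m=L-V$. There are finitely many diagrams of each order.

A *realization* of $D$ is a closed geodesic $\gamma$ cut into such arcs, so that the stretches of the $n$-th list form an encounter $e_n=(v^n,s^n,u^n)$ once those of sign $-$ are reversed. Reconnecting inside the encounters gives a closed curve. The closed geodesic $\gamma'$ homotopic to it is the *partner*.

Choose a smooth $\chi:[0,\infty)\to[0,1]$, equal to 1 near 0 and supported in $[0,c)$. Choose a smooth $\psi:\mathbb R\to[0,1]$, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. With $d_j$ the length of link $j$, define
$$\begin{aligned}\mathcal K_m&=\sum_{D\text{ of order }m}\frac{S_D}{L\prod_n2l_n},\\ S_D&=\sum_{\text{realizations}}\ \prod_n\chi(|u^n|)\prod_j\psi(d_j-R)\,\big(\langle\gamma,\gamma'\rangle+\langle\gamma,\bar\gamma'\rangle\big).\end{aligned}\tag{2.5}$$
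The denominator counts the descriptions of one reconnection: a first stretch of $\gamma$, and a direction and a first stretch for each encounter.

## 3. A gain of one derivative

For $|s|,|s'|,|u|\le3c$, let $\bar\rho_v(s,s',u)$ be the mean of $\rho_v(\cdot,u)$ between $s$ and $s'$. Put
$$Q_v(s,s',u)=\frac{\sqrt{\rho_v(s,u)\rho_v(s',u)}}{\bar\rho_v(s,s',u)} .$$

**Proposition 3.** *The function $u\mapsto Q_v(s,s',u)$ is bounded in $C^{1+\alpha}$, uniformly in $v,s,s'$.*

*Proof.* If $s=s'$ then $Q_v=1$, so let $s<s'$. Take $o=\pi v$; constants are uniform in $o$ because $M$ is compact. Put $\xi=\xi(s)$, $\xi'=\xi(s')$ and $I=[\xi,\xi']$. Write $\mathbf n,P,U$ and $\mathbf n',P',U'$ for the fields on $X$ attached to $\xi$ and $\xi'$. The angle from $\mathbf n$ to $\mathbf n'$ is $\theta(x)=\int_IP_\zeta(x)\,d\zeta$. Where $\theta<\pi$, put
$$h=\log\frac{P}{\tan(\theta/2)},\qquad h'=\log\frac{P'}{\tan(\theta/2)},\qquad q=\frac{h+h'}2 .$$
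We show that $q$ has $C^{1+\alpha}$ boundary values, and then identify them with $\log Q_v$.

*An identity.* We have $\nabla_Y\mathbf n=U\langle Y,\mathbf n^\perp\rangle\mathbf n^\perp$, and likewise for $\mathbf n'$. Hence $\mathbf n\theta=-U'\sin\theta$ and $\mathbf n'\theta=-U\sin\theta$. With (2.2), this gives $\mathbf nh=U'-U=-\mathbf n'h'$. Therefore
$$\mathbf nq=\tfrac12\langle\mathbf n-\mathbf n',\nabla h'\rangle.\tag{3.1}$$

*Both factors are small.* Where $\theta\le1$, and for all $j\ge0$, we claim that
$$|\nabla^j(\mathbf n-\mathbf n')|\lesssim\theta,\qquad|\nabla^{j+1}h|+|\nabla^{j+1}h'|\lesssim\theta^\alpha.\tag{3.2}$$
The first bound follows from $\mathbf n'-\mathbf n=\int_IP_\zeta\mathbf n_\zeta^\perp\,d\zeta$.

Similarly $|\nabla^j\theta|\lesssim\theta$. So $h$ has bounded derivatives of every positive order on a ball of small fixed radius about the given point $x$. Temporarily move $o$ to $x$, which changes $h$ by a constant. On that ball, Hölder continuity of $P_\zeta$ in $\zeta$ gives $\theta/P=\theta(x)(1+O(\theta(x)^\alpha))$. Thus $h$ has oscillation $O(\theta(x)^\alpha)$ there.

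Interpolating with derivatives of high order bounds each derivative of $h$, with an arbitrarily small loss in the exponent. As $\alpha<1$ is arbitrary, (3.2) follows for $h$. The same argument applies to $h'$.

*Boundary regularity.* Use the orthogonal coordinates $(p,r)=(\dot B_\xi,B_\xi)$ on the strip $|p|\le Cc$, $r\ge0$. Then $\partial_r=\mathbf n$ and $\partial_p=P^{-1}\mathbf n^\perp$. At $r=0$ we have $P\asymp1$ and $\theta\asymp|I|$. The angle $\theta$ decays exponentially in $r$, so $\partial_rh$ is integrable by (3.2). Hence $\theta\asymp|I|P\lesssim P$ on the strip. By (3.1) and (3.2),
$$|\partial_p^j\partial_rq|\lesssim P^{1+\alpha-j}\qquad(j=0,1,2).$$
So $q_\infty(p)=\lim_{r\to\infty}q(p,r)$ exists and has bounded derivative.

Consider an interval of values of $p$ of small length $\epsilon$. We have $|\partial_pP|\lesssim1$ and $\partial_rP=-UP$. So there is $r_0=O(\log(1/\epsilon))$ such that, on this interval, $P\gtrsim\epsilon$ for $r\le r_0$ and $P\lesssim\epsilon e^{-\kappa(r-r_0)}$ for $r\ge r_0$. Use $j=2$ in the first range and $j=1$ in the second. The oscillation of $\partial_pq_\infty$ on the interval is then $O(\epsilon^\alpha\log(1/\epsilon))$. Thus $\partial_pq_\infty$ is bounded in $C^\alpha$ for every $\alpha<1$.

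*Identification.* In visual angles at $x$, the Liouville density is $\rho(\zeta,\eta)/(P_\zeta(x)P_\eta(x))$. Let $x\to\eta$ along $(\xi,\eta)$. Seen from $x$, the arc $I$ shrinks to the antipode of $\eta$. By cocompactness, the ratio of the densities at $(\zeta,\eta)$ and $(\xi,\eta)$ tends to 1, uniformly for $\zeta\in I$. Hence $P_\zeta(x)/P_\xi(x)\to\rho(\zeta,\eta)/\rho(\xi,\eta)$, and
$$e^{q_\infty(p)}=\frac{2\sqrt{\rho(\xi,\eta)\rho(\xi',\eta)}}{\int_I\rho(\zeta,\eta)\,d\zeta},\qquad p=\partial_\xi G(\xi,\eta).$$
This is $Q_v$ times a factor independent of $u$. Finally, $Q_v=1$ at $u=0$, and $p$ is a $C^{1+\alpha}$ function of $u$ by (2.3). ∎

## 4. The encounter integral

Integrating over $l$-encounters, put
$$Z_l(k,\omega)=\int e^{ik\Delta(e)+i\omega t(e)}\,\chi(|u|)\,a(e)\,d\nu(e).$$

**Proposition 4.** *For $k\ge1$ and $|\omega|\le1$, write $Z_l(k,\omega)=Z_l(k,0)+i\omega Y_l(k,\omega)$.*

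(a) *$Y_l=O(k^{1-l})$. If $k\to\infty$ and $\omega\log k\to0$, then $k^{l-1}Y_l\to\Omega(2\pi)^{l-1}$.*

(b) *For every $\epsilon>0$ we have $Z_l(k,0)=O(k^{-l+\epsilon})$, and*
$$\frac1H\int_K^{K+H}|Z_l(k,0)|\,dk=O(K^{-l+\epsilon}H^{-1/2})\qquad(K,H\ge1).$$

*Proof.* Fix $v$ and $s$ with $|s|\le c$. Let $b(u)$ range over a bounded family of smooth functions supported in $|u|\le2c$. For $2\le i\le l$ put
$$z_i=s_i-s_{i-1},\qquad y_i=\int_0^{u_i}\bar\rho_v(s_i,s_{i-1},\cdot).$$
Then $\Delta=z\cdot y$ exactly, and
$$\int b\,a\,e^{ik\Delta}\,du=\int\mathcal B(y)e^{ikz\cdot y}\,dy=:\widehat{\mathcal B}(kz),\qquad\mathcal B=b\prod_{i=2}^lQ_v(s_i,s_{i-1},u_i).\tag{4.1}$$

Write $b$ as a Fourier series times a product of cutoffs supported in $|u_i|<3c$. Each map $y_i\mapsto u_i$ is $C^{1+\alpha}$. By Proposition 3, $\mathcal B$ is therefore a sum, with absolutely summable coefficients, of products $\prod_i\mathcal B_i(y_i)$ whose factors have bounded support and bounded $C^{1+\alpha}$ norm. Each factor satisfies
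$$|\widehat{\mathcal B}_i(\zeta)|\lesssim(1+|\zeta|)^{-1-\alpha},\qquad\int_{|\zeta|>K}|\widehat{\mathcal B}_i|^2\lesssim K^{-2-2\alpha}.\tag{4.2}$$
The second bound follows from Plancherel's theorem applied to differences of $\mathcal B_i'$.

(b) Average over a short time under the flow. This writes $Z_l(k,0)$ as the integral of (4.1) over $v$ and $c/2\le|s|\le c$, with a bounded weight and with $b=\chi(|s||u|/c)$.

In this region some $|z_i|\gtrsim1$. By (4.2), the corresponding factor is $O(k^{-1-\alpha})$. By Cauchy–Schwarz, the mean of its absolute value over $[K,K+H]$ is $O(K^{-1-\alpha}H^{-1/2})$. Integration over each of the other $l-2$ variables $z_j$ gives $O(1/k)$. Take $\alpha=1-\epsilon$.

(a) Let $t_-(v,s)$ be the time since the entrance and $t_+(v,u)$ the time until the exit. Choose a smooth $\chi_1$, supported in $[0,c)$ and equal to 1 on an interval containing $\operatorname{supp}\chi$. Put
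$$b_\omega(v,u)=\chi_1(|u|)+U(v)\,|u|\,\chi_1'(|u|)\,\frac{1-e^{i\omega t_+}}{i\omega}.$$
This is smooth in $u$, uniformly in $v$ and $\omega$, and equals 1 near $u=0$.

Along an encounter, the function $e^{i\omega t}\chi_1+e^{i\omega t(e)}(1-\chi_1)$ goes from 1 to $e^{i\omega t(e)}$. Its derivative is $i\omega e^{i\omega t}b_\omega$. Hence
$$Y_l=\int_{SM}\int_{|s|\le c}e^{i\omega t_-(v,s)}\,\widehat{\mathcal B}(kz)\,ds\,dv,\qquad b=b_\omega\,\chi(|s||u|/c).\tag{4.3}$$
Substitute $\zeta=kz$. By (4.2) the integrand has an integrable majorant, so $Y_l=O(k^{1-l})$.

For fixed $\zeta\ne0$ we have $s\to0$, $t_-=O(\log k)$ and $\mathcal B\to b_0(v,\cdot)$. Dominated convergence and Fourier inversion give
$$k^{l-1}Y_l\to(2\pi)^{l-1}\int_{SM} b_0(v,0)\,dv=\Omega(2\pi)^{l-1}.\qquad∎$$

## 5. Counting marked closed geodesics

For $g\in\Gamma\setminus\{1\}$ put $|g|=d(o,go)$. Let $\eta_g$ and $\xi_g$ be the endpoints of the rays from $o$ through $go$ and $g^{-1}o$. The points $g\xi_g$ and $\eta_g$ are antipodal. Define
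$$\mu(g)=\big(g'(\xi_g)\,\rho(g\xi_g,\eta_g)\big)^{-1}.$$
Taking $\xi=\xi_g$ in (2.4) gives
$$\begin{aligned}g'(\eta)&=\mu(g)\rho(\xi_g,\eta)\,\frac{\rho(g\xi_g,\eta_g)}{\rho(g\xi_g,g\eta)},\\ B_\eta(g^{-1}o)&=|g|+G(\xi_g,\eta)-G(g\xi_g,g\eta).\end{aligned}\tag{5.1}$$

We write $\approx$ for equality up to $O(e^{-\kappa R})$. The error is additive for points and lengths, and relative for weights.

Suppose $|g|\ge R$ and $\eta$ stays a fixed distance from $\xi_g$. By comparison geometry, $o$ and $\eta$ subtend an exponentially small angle at $g^{-1}o$. With (5.1), this gives
$$g\eta\approx\eta_g,\qquad g'(\eta)\approx\mu(g)\rho(\xi_g,\eta),\qquad B_\eta(g^{-1}o)\approx|g|+G(\xi_g,\eta).\tag{5.2}$$
Inserting (5.2) in $\rho(\xi,g\eta)g'(\eta)=\rho(g^{-1}\xi,\eta)(g^{-1})'(\xi)$ shows that $\mu(g^{-1})\approx\mu(g)$.

**Lemma 5.** *Let $|g_j|\ge R$ for $j\in\mathbb Z/L$. Suppose $\xi_j:=\xi_{g_{j-1}}$ and $\eta_j:=\eta_{g_j}$ stay a fixed distance apart. For large $R$, the axis of $h_j=g_jg_{j+1}\cdots g_{j-1}$ has endpoints $\approx(\xi_j,\eta_j)$. The corresponding closed geodesic satisfies*
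$$\ell_\gamma\approx\sum_j\big(|g_j|+G(\xi_j,\eta_j)\big),\qquad J_\gamma^{-1}\approx\prod_j\mu(g_j)\rho(\xi_j,\eta_j).$$

*Proof.* By (5.2), $h_j$ maps the complement of a small neighbourhood of $\xi_j$ exponentially close to $\eta_j$. The corresponding statement holds for $h_j^{-1}$. This locates the fixed points.

The attracting fixed points satisfy $g_j\zeta_{j+1}=\zeta_j$. The cocycle property gives $\ell_\gamma=\sum_jB_{\zeta_{j+1}}(g_j^{-1}o)$. The expanding eigenvalue $\Lambda$ of $\mathcal P_\gamma$ satisfies $\Lambda^{-1}=\prod_jg_j'(\zeta_{j+1})$, and $J_\gamma=\Lambda(1-\Lambda^{-1})^2$. Now apply (5.2). ∎

Put $\Gamma_0=\ker\Pi$ and $\Omega_0=\Omega\,[\Gamma:\Gamma_0]$. The next proof adapts the mixing argument of Margulis, in the form given by Roblin [Ro].

**Lemma 6.** *Let $C$ be a coset of $\Gamma_0$. Let $\Psi(\eta,\xi,t)$ be Hölder, with compact support in $t\ge R$. Then*
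$$\sum_{g\in C}\mu(g)\Psi(\eta_g,\xi_g,|g|)=\Omega_0^{-1}\int\Psi+O(e^{-\kappa R}\|\Psi\|).$$
*In particular, $\sum_{0<|g|\le t}\mu(g)=O(t)$.*

*Proof.* By a partition of unity, assume the support lies in $R\le t\le R+2$. Let $\beta_\epsilon\ge0$ be a standard bump on $X$ of integral 1, supported within $\epsilon$ of $o$. Consider
$$\sum_{g\in C}\int_0^\infty\!\!\int_{SX}\beta_\epsilon(\pi v)\,\beta_\epsilon(g^{-1}\pi\phi^tv)\,\Psi(v^+,g^{-1}v^-,t)\,dv\,dt .$$
We have $\int\beta_\epsilon P_\xi\,dx=1+O(\epsilon)$. By mixing on $\Gamma_0\backslash SX$, the sum equals $\Omega_0^{-1}\int\Psi+O(\epsilon'\|\Psi\|)$, where $\epsilon'=\epsilon+\epsilon^{-O(1)}e^{-\kappa R}$.

On the support of the $g$-th term, the argument of $\Psi$ is $(\eta_g,\xi_g,|g|)+O(\epsilon')$. Let $\tilde\beta(\xi,\eta)$ be the integral of $\beta_\epsilon$ along the geodesic $(\xi,\eta)$. Without $\Psi$, the $g$-th term is
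$$\iint\tilde\beta(\xi,g\eta)\,\tilde\beta(g^{-1}\xi,\eta)\,\rho(\xi,g\eta)\,g'(\eta)\,d\xi\,d\eta,$$
taken over $\xi$ at distance at least 1 from $\eta_g$ and $\eta$ at distance at least 1 from $\xi_g$. By (5.2), up to $O(\epsilon'\mu(g))$ this is
$$\mu(g)\int\tilde\beta(\xi,\eta_g)\rho(\xi,\eta_g)\,d\xi\int\tilde\beta(\xi_g,\eta)\rho(\xi_g,\eta)\,d\eta .$$
Both integrals are $1+O(\epsilon)$ by (2.1).

Choose $\epsilon=e^{-\kappa'R}$ with $\kappa'$ small. Taking first for $\Psi$ a cutoff in $t$ shows that $\sum\mu(g)=O(1)$ over $R-1\le|g|\le R+3$. Comparing the two evaluations for general $\Psi$ now proves the lemma. ∎

Given $(g_j)_{j\in\mathbb Z/L}$, consider $w_j\in SX$ and $t_j>0$ with
$$\phi^{t_j}w_j=g_jw_{j+1}.\tag{5.3}$$
Then $w_j$ is tangent to the axis of $h_j$, and the $w_j$ project to $L$ successive marks on $\gamma$. Let $d\mathbf r$ be the product of the arclength measures of the $w_j$ along these axes.

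**Proposition 7.** *Let $\Phi(w,t)$ be Hölder on $(SX)^L\times\mathbb R^L$. Suppose that on its support the $w_j$ lie in a fixed compact set and $R\lesssim t_j\lesssim T$. Then for any cosets $C_j$ of $\Gamma_0$,*
$$\sum_{g_j\in C_j}\frac1{J_\gamma}\int\Phi\,d\mathbf r=\Omega_0^{-L}\int\Phi\,dw\,dt+O(T^Le^{-\kappa R}\|\Phi\|).$$

*Proof.* On the support, $\xi_j\approx w_j^-$ and $\eta_j\approx w_j^+$, so Lemma 5 applies. Use coordinates $(w^-,w^+,r)$ with $r=-B_{w^+}(\pi w)$. By (5.2),
$$t_j\approx|g_j|+G(\xi_{j+1},\eta_{j+1})+r_{j+1}-r_j=:\tilde t_j .$$
Up to the stated error, the left side is therefore
$$\sum_{g_j\in C_j}\ \prod_j\mu(g_j)\rho(\xi_j,\eta_j)\int\Phi\big((\xi_j,\eta_j,r_j)_j,\tilde t\,\big)\,d\mathbf r .$$
Apply Lemma 6 to each $g_j$ in turn. Then change variables from $|g_j|$ to $\tilde t_j$ and use (2.1). ∎

## 6. Proof of Theorem 2

Fix $0\le\beta\in C_c^\infty(SX)$ with $\sum_g\beta\circ g=1$. Note that $e^{-\kappa R}$ decays faster than any power of $k$.

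For $m=0$, apply Proposition 7 with $L=1$ and $\Phi=\beta(w)\,tf(t/T)$. The integral of $\beta$ produces the primitive period. Iterates are negligible, since $J_{\gamma^n}\gtrsim J_\gamma e^{\kappa n\ell_\gamma}$ for $n\ge2$. The mean of $\operatorname{tr}x\cdot2\operatorname{Re}\operatorname{tr}x$ over $\Pi(\Gamma)$ is $1+\iota^2$. Hence $\mathcal K_0\to(1+\iota^2)\int\tau f$.

Now fix a diagram $D$ of order $m\ge1$.

### Step 1. Reduction to an integral

Lift each encounter of a realization to $SX$, giving the lift the weight $\beta(v^n)$. Let $w_j$ be the tangent to $\gamma$ at the entrance of the lifted stretch $j$. This determines $g_j$ through (5.3).

The partner is a cyclic word in which each $g_j$ occurs once, possibly inverted. In the notation of Lemma 5, the pairs $\{\xi_j,\eta_j\}$ for $\gamma$ are $\approx\{\xi(s_i),\eta(u_i)\}$. Those for $\gamma'$ are $\approx\{\xi(s_i),\eta(u_{i+1})\}$. Since $G$ and $\rho$ are symmetric and $\mu(g^{-1})\approx\mu(g)$, Lemma 5 gives
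$$\ell_\gamma-\ell_{\gamma'}\approx\sum_n\Delta(e_n),\qquad\frac{J_\gamma}{J_{\gamma'}}\approx\prod_{n,i}\frac{\rho_{v^n}(s^n_i,u^n_{i+1})}{\rho_{v^n}(s^n_i,u^n_i)}.\tag{6.1}$$

To apply Proposition 7, let each mark slide by a small time $r_j$, weighted by a bump of integral 1. The map $(e,r_1,\dots,r_l)\mapsto(\pm\phi^{r_i}\sigma_v(s_i,u_i))_i$ is a $C^\alpha$ chart of $(SX)^l$. In it, Liouville measure is
$$\prod_i\rho_v(s_i,u_i)\,d\nu\,dr_1\cdots dr_l .$$
This density and the square root of the ratio in (6.1) multiply to $a(e)$. For fixed marks, the link length $d_j$ is a translate of $t_j$.

Cut off smoothly the region where some $|u^n|\le k^{-L-1}$. The resulting test function has Hölder norm polynomial in $k$. The discarded region contributes $O(T^Lk^{-L-1})$ to the integral. It contributes the same order to the sum, by Proposition 7 applied to a majorant.

Summing over cosets, we obtain
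$$S_D=E_D\Big(\frac T\Omega\Big)^L\int W_k\Big(\frac{\sum l_nt(e_n)}T,\frac{\sum\Delta(e_n)}T\Big)\prod_ne^{ik\Delta(e_n)}\chi\,a\,d\nu(e_n)+o(1).\tag{6.2}$$
Here $E_D$ is the mean of $\operatorname{tr}\Pi(\gamma)\cdot2\operatorname{Re}\operatorname{tr}\Pi(\gamma')$ when the $\Pi(g_j)$ are independent and uniform in $\Pi(\Gamma)$. The function $W_k$ is
$$W_k(x,y)=\int_{\mathbb R^L}F\Big(x+\sum_j\tau_j,\,y\Big)\prod_j\psi(T\tau_j-R)\,d\tau,\qquad F(\tau,y)=\tau(\tau-y)f(\tau-y/2).$$

### Step 2. Evaluation

Since $R/T\to0$, the functions $W_k$ converge locally, with all derivatives, to
$$W(x,y)=\int_0^\infty F(x+\tau,y)\frac{\tau^{L-1}}{(L-1)!}\,d\tau .$$
Only $x\ge0$ and $|y|\le1$ occur in (6.2), and there $W_k$ vanishes for large $x$. After multiplying by a fixed cutoff, we may write
$$W_k(x,y)=\iint\check W_k(\omega,\omega')\,e^{i(\omega x+\omega'y)}\,d\omega\,d\omega',$$
with $\check W_k$ rapidly decreasing, uniformly in $k$. Then
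$$S_D=E_D\iint\check W_k\prod_n\Big(\frac T\Omega\Big)^{l_n}Z_{l_n}\Big(k+\frac{\omega'}T,\frac{l_n\omega}T\Big)\,d\omega\,d\omega'+o(1).$$
The range $|\omega|+|\omega'|>\sqrt k$ is negligible.

We have $T/\Omega=Nk/2\pi$. By Proposition 4(a), a factor with $l_n=l$ equals
$$il\omega N^{l-1}(1+o(1))+(T/\Omega)^lZ_l(k+\omega'/T,0).$$
By Proposition 4(b), the second term is $O(k^\epsilon)$, and its absolute value has mean $O(K^{\epsilon-\delta/2})$ on $[K,K+K^\delta]$. Take $\epsilon<\delta/(2V)$. Then every product containing such a term tends to zero in mean. Consequently, in mean,
$$S_D\to E_DN^m\Big(\prod_nl_n\Big)\partial_x^VW(0,0)=E_DN^m\Big(\prod_nl_n\Big)\frac{(-1)^V}{(m-1)!}\int\tau^{m+1}f(\tau)\,d\tau.\tag{6.3}$$

### Step 3. The character average

Build a surface $\Sigma$ from one band for each link and one disc for each list. The bands are attached to each disc in the cyclic order exit 1, entrance 1, exit 2, entrance 2, and so on. Attach them so that one side of each band follows $\gamma$ and the other follows $\gamma'$.

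Then $\Sigma$ has two boundary circles and Euler characteristic $-m$. It is orientable exactly when the signs are constant on each list; we then call $D$ orientable.

The independent $\Pi(g_j)$ give a uniformly random homomorphism $\pi_1\Sigma\to\Pi(\Gamma)$. In a suitable free basis, and up to conjugacy and inversion, one boundary word is $x$. The other is $x[y_1,z_1]\cdots[y_{m/2},z_{m/2}]$ in the orientable case, and $xy_1^2\cdots y_m^2$ otherwise.

By Schur orthogonality, the mean of $\Pi([y,z])$ is $N^{-2}I$, and the mean of $\Pi(y^2)$ is $(\iota/N)I$. Hence
$$E_DN^m=\begin{cases}1+\iota^2,&D\text{ orientable},\\(1+\iota^2)\,\iota^m,&\text{otherwise.}\end{cases}$$
Orientable diagrams have even order. So by (2.5) and (6.3), Theorem 2 follows from the next lemma, which gives $c_m=(-2\iota)^m/m$.

### Step 4. The sum over diagrams

**Lemma 8.** *Summing over diagrams of order $m\ge1$,*
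$$\sum_D\frac{(-1)^V}{2^VL}=\frac{(-2)^m(m-1)!}{2m},\qquad\sum_{D\text{ orientable}}\frac{(-1)^V}{2^VL}=0 .$$

These are the combinatorial identities of [MHBHA]. We include a short proof, in the spirit of the matrix integrals of [MHBHA, MN].

*Proof.* Integrate over real $p\times q$ matrices $Z$ of operator norm less than 1:
$$\mathcal Z(x)=(2\pi x)^{-pq/2}\int\exp\Big(-\frac1{2x}\sum_{l\ge1}\operatorname{tr}(Z^*Z)^l\Big)\,dZ .$$
Laplace's method and Wick's rule give an expansion as $x\downarrow0$, whose coefficients are polynomials in $p,q$.

In $\operatorname{tr}(Z^*Z)^l=\sum\prod_iZ_{a_ib_i}Z_{a_ib_{i+1}}$, call the two factors exit $i$ and entrance $i$. Wick pairings are then links. Row indices follow the original connections, and column indices follow the reconnections. A pairing on $V$ numbered lists has weight $(-1/2)^Vx^{L-V}/V!$, times $p$ for each original circle and $q$ for each reconnected circle.

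If there is one circle of each kind, the $2L$ choices of a direction and a first stretch turn the pairing into a diagram with numbered lists. So the coefficient of $pq\,x^m$ is half the first sum.

Now substitute $Z=Y(1+Y^*Y)^{-1/2}$. In singular value coordinates, the Jacobian is $\det(1+Y^*Y)^{-\sigma}$ with $\sigma=(p+q+1)/2$. Thus
$$\mathcal Z=\mathbb E\det(1+Y^*Y)^{-\sigma},$$
where $Y$ has independent centred Gaussian entries of variance $x$. The coefficient of $x^m$ is a polynomial in $p,q,\sigma$ divisible by $pq$. To find the coefficient of $pq$, we may therefore put $\sigma=1/2$.

For a standard Gaussian $y\in\mathbb R^q$,
$$\mathbb E\det(1+Y^*Y)^{-1/2}=\mathbb E\,e^{-|Yy|^2/2}=\mathbb E\,(1+x|y|^2)^{-p/2}.$$
The coefficient of $x^m$ is $\binom{-p/2}{m}\,q(q+2)\cdots(q+2m-2)$. Its coefficient of $pq$ is $(-2)^m(m-1)!/(4m)$. This proves the first identity.

For complex matrices, with $1/x$ in place of $1/(2x)$, pairings join entrances to exits. The coefficient of $pq\,x^m$ is then $\sum(-1)^V/L$ over diagrams with all signs $+$. Reversing lists together with their signs shows that this equals the second sum. The Jacobian exponent is now $\sigma=p+q$, so we may put $\sigma=0$, and the coefficient vanishes. ∎

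## 7. Proof of Theorem 1

Take $\Pi$ trivial, $H=k^\delta$ and $R=\log^2k$. Write $\varphi(y)=\int\check\varphi(z)e^{izy}\,dz$. Multiplying $e^{iky}$ or $\cos ky$ by $\varphi(Hy)$ averages it over the frequencies $k+Hz$. Those with $|Hz|>k^{(1+\delta)/2}$ are negligible.

### Step 1. Crossings are encounters

Let $D_0$ be the diagram with the single list $(1,2)$ and signs $(+,-)$. Choose $\chi$ with very small support.

Let $w_1,w_2$ be the initial vectors of a self-crossing, and let $\varepsilon$ be the angle between $w_1$ and $-w_2$. Both loops have length at least the systole. Cutting a corner of $c_1c_2^{-1}$ therefore gives $\ell_\gamma-\ell_{\gamma'}\gtrsim\varepsilon^2$. So only $\varepsilon=O(H^{-1/2})$ contributes.

For such a crossing, $-w_2=\phi^r\sigma_{w_1}(s,u)$ with $r,s,u$ small. The two geodesics cross, so $su>0$. Flowing back until $|s|=c$ gives an encounter with $\chi(|u|)=1$. Its stretches are separated by links of positive length, since otherwise some unit vector would be $O(c)$-close to its own negative. We thus obtain a realization of $D_0$, with the same partner up to orientation.

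Conversely, take a realization of $D_0$ with $su>0$ and $\chi(|u|)\ne0$. Its second stretch starts and ends on opposite sides of the first, so their lifts cross exactly once.

The sum in Theorem 1 is therefore a sum over realizations of $D_0$ with $su>0$, weighted by $\chi$. With $\psi_j=\psi(d_j-R)$, split it according to
$$1=\psi_1\psi_2+(1-\psi_1)+\psi_1(1-\psi_2).$$

### Step 2. Both links long

The condition $su>0$ is equivalent to $\Delta>0$, and is locally constant where $u\ne0$. As in (6.2), the first part equals
$$\Big(\frac T\Omega\Big)^2\int_{\Delta>0}2\cos(k\Delta)\,\varphi(H\Delta)\,W_k\Big(\frac{2t(e)}T,\frac\Delta T\Big)\chi\,a\,d\nu+o(1).$$
Expand $W_k$ to first order at the origin. The remainder contributes at most a constant times $\int_{|\Delta|\lesssim1/H}(1+t(e))^2\,d\nu=o(1)$. It remains to evaluate
$$I[h]=\int_{\Delta>0}2\cos(k\Delta)\,\varphi(H\Delta)\,h\,\chi\,a\,d\nu\qquad\text{for }h=1,\ t(e),\ \Delta .$$

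The 2-encounters with $|\Delta|$ small correspond to the $\Gamma$-orbits of quadruples $(\xi_1,\xi_2,\eta_1,\eta_2)$ bounding a box of geodesics of small Liouville measure. That measure is $|\Delta|$. In these terms,
$$a\,d\nu=\prod_{i,j=1}^2\rho(\xi_i,\eta_j)^{1/2}\;d\xi_1\,d\xi_2\,d\eta_1\,d\eta_2 .$$
Exchanging $\eta_1$ and $\eta_2$ preserves this measure and changes the sign of $\Delta$. By Proposition 4(b),
$$I[1]=\int\check\varphi(z)\,Z_2(k+Hz,0)\,dz=o(k^{-2}).$$

For the other two integrals, restricting to $\Delta>0$ and using $2\cos k\Delta$ replaces $\mathcal B(y)$ in (4.1) by $\mathcal B(\operatorname{sgn}(s)|y|)$. This function has the same value at 0. One integration by parts shows that its Fourier transform is still $O((1+|\zeta|)^{-1-\alpha})$.

The argument from (4.3), with $\omega=0$, therefore gives $I[t(e)]=(2\pi\Omega/k)(1+o(1))$. The pointwise argument for Proposition 4(b) gives $I[\Delta]=O(k^{-1-\alpha})$. Hence the first part converges to
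$$2\,\partial_xW(0,0)=-2\int\tau^2f(\tau)\,d\tau .$$

### Step 3. A short link

We show that the part weighted by $1-\psi_1$ tends to zero. Link 1 joins the two exits. Lift the encounter, weighting the exit vector of the first stretch by $\beta$. Let $(\xi_i,\eta_i)$ be the geodesics carrying the two stretches.

Link 1 determines an element $b\in\Gamma$, and the rest of the orbit an element $g$, with
$$\eta_1=b\xi_2,\qquad\eta_2=b^{-1}\xi_1,\qquad|b|\le R+O(1),\qquad|g|\asymp T .$$
The geodesics $\gamma,\gamma'$ are represented, up to orientation, by $bg$ and $b^{-1}g$. We keep $b$ fixed and sum over $g$.

*Uniformity in $b$.* If $|b|$ is large, then $\eta_b$ is near $\eta_1$ and $\xi_b$ is near $\eta_2$. So both stay away from $\xi_1$ and $\xi_2$. By (5.1), near $\xi_1,\xi_2$ the maps $b^{\pm1}$ are uniformly Lipschitz, and the functions
$$\log\big((b^{\pm1})'(\xi)/\mu(b)\big),\qquad B_\xi(b^{\mp1}o)-|b|$$
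are uniformly bounded in $C^\alpha$. The same is trivially true for the finitely many other $b$.

The length $d_1$ is $B_{\xi_2}(b^{-1}o)$ plus a $C^\alpha$ function of the four endpoints. It stays away from 0, because the link nearly reverses a unit vector. Hence the weight $\beta\chi(1-\psi_1)$ is a uniformly $C^\alpha$ function of $(\xi_1,\xi_2)$. It is supported where $|\xi_1-\xi_2|$ is very small and $|\eta_1-\eta_2|\asymp c$.

*Summation over $g$.* Argue as in Lemma 5, applying (5.2) to $g$ only. With errors $O(e^{-\kappa T})$, we obtain $(\xi_1,\xi_2)=(\xi_g,\eta_g)$ and
$$\begin{aligned}\ell(b^{\pm1}g)&=|g|+G(\xi_1,b^{\pm1}\xi_2)+B_{\xi_2}(b^{\mp1}o),\\ J(b^{\pm1}g)^{-1}&=\mu(g)\,\rho(\xi_1,b^{\pm1}\xi_2)\,(b^{\pm1})'(\xi_2).\end{aligned}$$
Let $\Delta_b(\xi_1,\xi_2)$ be the difference of the two length expressions. By (2.4), it vanishes when $\xi_1=\xi_2$. By (2.3),
$$\partial_{\xi_1}\Delta_b=\int_{b^{-1}\xi_2}^{b\xi_2}\rho(\xi_1,\eta)\,d\eta .$$
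This derivative is uniformly $C^\alpha$. Its absolute value is comparable to $c$, since $b\xi_2=\eta_1$ and $b^{-1}\xi_2=\eta_2+O(|\xi_1-\xi_2|)$.

For fixed $\xi_2$, the condition $su>0$ puts $\xi_1$ on one side of $\xi_2$. Smooth this condition on the strip $|\xi_1-\xi_2|\le k^{-2}$. By Lemma 6, the total cost over all $b$ is $O(TRk^{-2})$.

Now apply Lemma 6 to $g$. Integration over $|g|$ gives $T$ times a smooth function of $\Delta_b/T$. Substituting $y=|\Delta_b|$ for $\xi_1$, the contribution of $b$ becomes
$$T\mu(b)\int d\xi_2\int_0^\infty\cos(ky)\,\varphi(Hy)\,h(y)\,dy .$$
Here $h$ has bounded support and bounded $C^\alpha$ norm, uniformly in $b$, $\xi_2$ and $k$.

The even extension of $h$ is also $C^\alpha$. So its Fourier transform has $L^2$ norm $O(k^{-\alpha})$ on frequencies above $k/2$. By Cauchy–Schwarz, the inner integral is $O(k^{-\alpha}H^{-1/2})$. Since $\sum_b\mu(b)=O(R)$, the whole part is
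$$O(k^{1-\alpha-\delta/2}\log^2k)+o(1).$$
This tends to zero for $\alpha>1-\delta/2$.

The part weighted by $\psi_1(1-\psi_2)$ is treated in the same way, with entrances and exits exchanged. Outside the discarded strip the encounter has duration $O(\log k)$, so $\psi_1=1$ there. This proves Theorem 1. ∎
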